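\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Guerra's relations in the $3-d$ Ising spin glass: sharp
inequalities and a two replica test of ultrametricity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Gaussian Ising spin glass in fixed dimension, with no
perturbation added to the Hamiltonian. We prove that Guerra's two overlap
relations hold as inequalities at every size and temperature. In
particular, the parameter $G$ that measures the sample to sample
fluctuations never exceeds $1/3$. We then prove that equality is rigid: if
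one scalar relation, for $e^{q^2}$, holds in the large volume limit, then
the overlaps are ultrametric and have the Mean Field law for any number of
replicas. The converse also holds. The test needs only two replicas per
sample.
\end{abstract}

\section{Introduction}

It is not known whether the equilibrium states of a three dimensional spin
glass are organized as in Mean Field theory. I\~niguez, Parisi and
Ruiz-Lorenzo \cite{IPR} approached the question with three replicas. Their
data obeyed two relations of Guerra \cite{GUERRA}, but left ultrametricity
undecided. In an appendix they argued that ultrametricity, \emph{together
with} Guerra's relation for $q^2$, forces the Mean Field law of three
overlaps.

Later work has started from the infinite family of Ghirlanda--Guerra
identities \cite{GG}, one for each number of replicas and each pair of test
functions. With ultrametricity they determine the law of all the overlaps
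\cite{BR}, and Panchenko proved that they imply ultrametricity \cite{PAN}.
The whole family has been established for the unperturbed
Sherrington--Kirkpatrick model \cite{AL}, for local overlaps on the lattice
in a Gaussian field as $d\to\infty$ \cite{ALMP}, and in fixed dimension
after a generic perturbation of the Hamiltonian \cite{CMS}. For the
unperturbed model in fixed dimension, the identities linear in the link
overlap are available \cite{CG}. Simulations can test only a few low order
consequences of the family, such as $G=1/3$ \cite{MNZ,RS} or the variance of
the cumulative overlap distribution \cite{JANUS}. These have been regarded
as necessary conditions for the Mean Field picture.

In this paper we show that one such condition is also sufficient, and that
it can fail in only one direction. The results are the following.
\begin{itemize}
\item Guerra's relations are inequalities in every finite system, for every
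function of the overlap. Thus $G\le 1/3$, and the constant is sharp.
\item The single relation for $e^{q^2}$ implies all the Ghirlanda--Guerra
identities. Ultrametricity, which is a hypothesis in \cite{IPR}, becomes a
conclusion, and the law is obtained for any number of replicas.
\item The statement in the appendix of \cite{IPR} is true in the form given
there, with $q^2$ alone. Its derivation passes from one moment to an
equation between functions, a step that is false for general overlap
arrays, so it needs a different proof.
\end{itemize}

Our starting point is the log-concavity of the couplings conditioned on
replicas, used through the Brascamp--Lieb inequality. This idea is not
ours: see \cite{ALMP,MMP,BM} and the references there. It gives the
concavity of the free energy in the variances of the couplings
\cite{CHI,ALMP}, and the bound $\Gamma\le2\Delta$ below is a form of that
result. The bound $\Delta\ge0$ uses the Hessian in the same way as
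\cite{BM}. To our knowledge, the bound $G\le1/3$ and the rigidity of the
equality case are new. We do not prove that equality holds in three
dimensions, and we report no simulations.

\section{Model and observables}

The spins are $\sigma\in\{-1,1\}^N$ and the Hamiltonian is
\begin{equation}
{\cal H}=-\sum_{e\in B}J_e\,\sigma_e,\qquad
\sigma_e=\prod_{i\in e}\sigma_i ,
\label{model}
\end{equation}
where $B$ is a finite family of sets of sites. The $J_e$ are independent,
each with a symmetric log-concave density, and $0<\beta<\infty$. The model
of \cite{IPR} is the case where $B$ is the set of bonds of a cubic lattice
and the $J_e$ are standard Gaussians. We write $\lan\cdot\ran$ for the
thermal average, a bar for the disorder average, and
$\E=\overline{\lan\cdot\ran}$. The symbols $\Var$ and $\Cov$ without a
subscript refer to $\E$.

For replicas $\sigma^1,\sigma^2,\dots$ let $\sigma^a\sigma^b$ be the site by
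site product. For a function $\psi$ on $\{-1,1\}^N$ put
$\psi_{ab}=\psi(\sigma^a\sigma^b)$. The examples we have in mind are
functions of the overlap and of the link overlap,
\[
q_{ab}=\frac1N\sum_i\sigma_i^a\sigma_i^b,\qquad
\ell_{ab}=\frac1{|B|}\sum_{e\in B}\sigma^a_e\sigma^b_e .
\]
Define
\begin{equation}
v=\Var\psi_{12},\qquad t=\Cov(\psi_{12},\psi_{13}),\qquad
s=\Cov(\psi_{12},\psi_{34}).
\end{equation}
Here $s$ is the sample to sample variance of $\lan\psi_{12}\ran$, so two
replicas per sample suffice to measure $v$ and $s$. Our observables are
\begin{equation}
\Delta(\psi)=v-2t,\qquad \Gamma(\psi)=v-3s,\qquad G(\psi)=s/v\quad(v>0).
\end{equation}
Guerra's relations are $\Gamma=0$ and $\Delta=0$. For $\psi=q^2$ they are
equations (2) and (3) of \cite{IPR}, and $G$ is the parameter of \cite{MNZ}.

We call $R(\tau)=\sum_A c_A\prod_{i\in A}\tau_i$ a \emph{positive overlap}
if $c_A\ge0$, $\sum_Ac_A=1$ and $R\ge0$. Both $q^2$ and $(1+\ell)/2$ are
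positive overlaps. The array $(R_{ab})$ is positive semidefinite, has
entries in $[0,1]$ and unit diagonal, and its law is invariant under
permutations of the replicas. By a \emph{limit} we mean a subsequential
limit in law of this array, along any sequence of models (\ref{model}) at
any temperatures. Limits exist by compactness.

A limit is \emph{ultrametric} if $R_{12}\ge\min(R_{13},R_{23})$ almost
surely. It satisfies GG$(\phi)$ if, for all $n\ge2$ and all bounded
measurable functions $f$ of the overlaps of $n$ replicas,
\begin{equation}
\E f\,\phi(R_{1,n+1})=\frac1n\,\E f\;\E\phi(R_{12})
+\frac1n\sum_{a=2}^n\E f\,\phi(R_{1a}).
\label{gg}
\end{equation}

We shall use three published results.
\begin{description}
\item[Brascamp--Lieb \cite{BL}.] Under a probability density $e^{-U}$ with
$U$ smooth and $\nabla^2U>0$, every bounded smooth $F$ has
$\Var F\le\E\,\nabla F\cdot(\nabla^2U)^{-1}\nabla F$.
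\item[Dovbysh--Sudakov \cite{DS,BOOK}.] A limit can be represented as
$R_{ab}=x^a\cdot x^b$ for $a\ne b$, where the $x^a$ are independent samples
from a random probability measure $\eta$ on the unit ball of a separable
Hilbert space.
\item[Panchenko, Baffioni--Rosati \cite{PAN,BR,BOOK}.] If GG$(\phi)$ holds
for every bounded measurable $\phi$, the array is ultrametric and its law
is determined by the law $\zeta$ of $R_{12}$. It is the law of the Ruelle
cascade with parameter $\zeta$, which itself satisfies these identities.
\end{description}
We call this law the \emph{Mean Field law}. Its three replica marginal is
the one considered in \cite{IPR}. The case where $\zeta$ is a point mass is
included.

\section{$\Delta$, $\Gamma$ and $G$}

\begin{theorem}\label{ineq}
For every model (\ref{model}) and every function $\psi$,
\begin{equation}
0\le\Gamma\le2\Delta,\qquad \Delta^2\le5\,v\,\Gamma .
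\label{main}
\end{equation}
In particular $G\le1/3$. Moreover, for every $n\ge2$ and every function $f$
of $\sigma^1\sigma^2,\dots,\sigma^1\sigma^n$,
\begin{equation}
\Big|\E f\Big(\psi_{1,n+1}-\frac1n\E\psi_{12}
-\frac1n\sum_{a=2}^n\psi_{1a}\Big)\Big|
\le\sqrt{\frac{\Delta(\psi)\,\E f^2}{n}} .
\label{allgg}
\end{equation}
\end{theorem}

For $\psi=q^2$, the first conclusion reads
\begin{equation}
\overline{\lan q^2\ran^2}\le\frac23\,\overline{\lan q^2\ran}^{\,2}
+\frac13\,\overline{\lan q^4\ran},\qquad
\overline{\lan q_{12}^2q_{13}^2\ran}\le\frac12\,\overline{\lan q^2\ran}^{\,2}
+\frac12\,\overline{\lan q^4\ran},
\end{equation}
for every lattice size and temperature.

To prove the theorem we pass to the gauge of the first replica. Put
$K_e=\beta J_e\sigma^1_e$ and $\tau^a=\sigma^1\sigma^a$. Let
$\chi(\tau)=(\tau_e)_{e\in B}$ and
\[
\Phi(K)=\log\sum_\tau e^{K\cdot\chi(\tau)},\qquad
\mu_K(\tau)=e^{K\cdot\chi(\tau)-\Phi(K)} .
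\]
Given $K$, the configurations $\tau^2,\tau^3,\dots$ are independent with
law $\mu_K$. We write $\Var_K$ and $\Cov_K$ for variances and covariances
under $\mu_K$. Let $\rho$ be the density of $\beta J$. It is invariant
under changes of sign, and $\Phi$ is gauge invariant. Hence the density of
$K$ given $\tau^2,\dots,\tau^n$ is proportional to
\begin{equation}
\rho(K)\exp\Big(K\cdot\sum_{a=1}^n\chi(\tau^a)-n\Phi(K)\Big).
\label{posterior}
\end{equation}
For $n=1$ this is the unconditioned density of $K$.

We may assume that $-\log\rho$ is smooth with positive Hessian. In the
general case, convolve $\rho$ with a narrow Gaussian and multiply it by a
wide one. Theorem \ref{ineq} involves only averages of bounded functions of
$J$, so it passes to the limit.

\begin{lemma}\label{bl}
Fix $n\ge1$ and $\tau^2,\dots,\tau^n$. Let $F(K)$ be bounded and smooth,
with $\nabla F=\Cov_K(\varphi_K,\chi)$ for some function $\varphi_K(\tau)$.
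Then
\[
\Var(F\mid\tau^2,\dots,\tau^n)\le
\frac1n\,\E[\Var_K\varphi_K\mid\tau^2,\dots,\tau^n].
\]
\end{lemma}

\begin{proof}
Let $M$ be the Hessian of minus the logarithm of (\ref{posterior}). It is at
least $n\nabla^2\Phi=n\Cov_K(\chi,\chi)$. Therefore
\begin{align*}
\nabla F\cdot M^{-1}\nabla F&=\sup_u\,[2u\cdot\nabla F-u\cdot Mu]\\
&\le\sup_u\,[2\Cov_K(\varphi_K,u\cdot\chi)-n\Var_K(u\cdot\chi)]
\le\frac1n\Var_K\varphi_K .
\end{align*}
Now apply the Brascamp--Lieb inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
Subtracting a constant, assume $\E\psi_{12}=0$. On the space of such
centred functions, with scalar product $(\phi,\psi)=\E\phi_{12}\psi_{12}$,
define symmetric operators $T$ and $S$ by
\[
(\phi,T\psi)=\E\phi_{12}\psi_{13},\qquad
(\phi,S\psi)=\E\phi_{12}\psi_{34}.
\]
For $a=1,2$ let $g_a$ be the thermal average of $\psi_{a3}$ over $\sigma^3$
alone. Then
\[
\E g_a^2=t,\qquad \E g_1g_2=s,\qquad \E[g_a\mid\tau^2]=(T\psi)(\tau^2).
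\]
The last equality holds for both values of $a$ because $\tau^2$ is
unchanged when replicas 1 and 2 are exchanged. Since
$s=\overline{\lan g_1\ran^2}$, we have $0\le S\le T$. For fixed $\tau^2$,
the gradient of $g_a$ in $K$ is $\Cov_K(\psi_{a3},\chi(\tau^3))$.

\emph{One replica.} Lemma \ref{bl} with $n=1$ and $F=g_1$ gives $t\le v-t$.
Thus $\Delta\ge0$ and $0\le T\le1/2$.

\emph{Two replicas.} Apply Lemma \ref{bl} with $n=2$ to $F=g_1\pm g_2$, and
average over $\tau^2$. We have
\[
\E F^2=2t\pm2s,\qquad
\E\Var_K(\psi_{13}\pm\psi_{23})=2v\pm2t-(2t\pm2s).
\]
For the minus sign $\E[F\mid\tau^2]=0$. We obtain $2t-2s\le v-2t+s$, which
is $\Gamma\le2\Delta$. For the plus sign $\E[F\mid\tau^2]=2T\psi$, and we
obtain
\[
2t+2s-4\|T\psi\|^2\le v-s .
\]
This holds for every $\psi$, so as operators
\begin{equation}
D:=1-3S\ \ge\ 2T(1-2T)\ \ge\ 0 .
\label{operator}
\end{equation}
The last inequality is the one replica bound. Hence
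$\Gamma=(\psi,D\psi)\ge0$.

\emph{The bound on $\Delta$.} Put $\phi=(1-2T)\psi$. Then
\[
\Delta=(\phi,\psi)=(\phi,D\psi)+3(\phi,S\psi).
\]
Since $0\le D\le1$ and $0\le1-2T\le1$, we have $\|D\psi\|^2\le\Gamma$ and
$\|\phi\|^2\le v$. By (\ref{operator}),
\[
(\phi,S\phi)\le(\phi,T\phi)=(\psi,T(1-2T)^2\psi)\le\Gamma/2 ,
\]
and $(\psi,S\psi)\le v/3$. The Cauchy--Schwarz inequality gives
$\Delta\le(1+\sqrt{3/2})\sqrt{v\Gamma}$, and $(1+\sqrt{3/2})^2<5$.

\emph{Any number of replicas.} Let $F(K)=\E[f\mid K]$ and
$f_a(\tau)=\E[f\mid K,\tau^a=\tau]$. Then $\nabla F=\Cov_K(\varphi,\chi)$
with $\varphi=\sum_{a=2}^nf_a$. Apply Lemma \ref{bl}, without conditioning,
to $F+zg_1$. For every real $z$,
\[
0\le\E\Var_K(\varphi+z\psi)-\Var(F+zg_1)=Q_0+2zQ_1+z^2\Delta ,
\]
where $Q_0\le\E\Var_K\varphi$ and
\[
Q_1=\sum_{a=2}^n\E f(\psi_{1a}-g_1)-\E fg_1
=\E f\Big(\sum_{a=2}^n\psi_{1a}-n\psi_{1,n+1}\Big).
\]
Given $K$, the variables $f_a(\tau^a)$ are independent projections of $f$.
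So $\sum_a\Var_Kf_a\le\Var(f\mid K)$, and $Q_0\le(n-1)\E f^2$. The
inequality $Q_1^2\le Q_0\Delta$ now gives (\ref{allgg}).
\end{proof}

The constant $1/3$ cannot be improved. For two spins and one Gaussian bond,
put $m=\tanh\beta J$. Then
\[
G(q^2)=\frac{\Var(m^2)}{1-(\E m^2)^2}\ \longrightarrow\
\frac{\int\cosh^{-4}}{2\int\cosh^{-2}}=\frac13\qquad(\beta\to\infty),
\]
in agreement with the zero temperature result of \cite{RS}. Some assumption
on the couplings is also necessary. If the bond is absent with probability
$1-p$, the same limit is $p/(1+p)$, which exceeds $1/3$ for $p>1/2$.

\section{$B_{q-q}$ and ultrametricity}

The numerator of the cumulant $B_{q-q}$ of \cite{IPR} is the mean squared
difference between the two smallest of $|q_{12}|$, $|q_{13}|$, $|q_{23}|$.
It tends to zero exactly when every limit of $(q_{ab}^2)$ is ultrametric.
The next theorem shows that this can be decided without a third replica.

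\begin{theorem}\label{rigid}
Let $R$ be a positive overlap, and consider a sequence of models along
which $(R_{ab})$ converges in law. Let $\psi$ be a continuous function on
$[0,1]$, and assume one of the following.
\begin{enumerate}
\item[(a)] $\psi(r)=\sum_{k\ge0}a_kr^k$ on $[0,1]$, with $a_k>0$ for all
$k\ge1$.
\item[(b)] $\psi$ is strictly increasing and the limit is ultrametric.
\end{enumerate}
Then the limit has the Mean Field law if and only if $\Gamma(\psi(R))\to0$.
The same is true with $\Delta$ in place of $\Gamma$.
\end{theorem}

Theorem \ref{ineq} bounds $\Delta$ from below. The matching upper bound
comes from the following lemma, which is proved in the appendix. For a
limit array we write $\Delta(\phi)$ for the value of $v-2t$ computed from
the variables $\phi(R_{ab})$.

\begin{lemma}\label{face}
Let $\phi,\phi'$ be continuous on $[0,1]$, with $\psi=\phi+\phi'$
nondecreasing. Suppose that, almost surely, $\phi(x\cdot x')$ and
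$\phi'(x\cdot x')$ are positive semidefinite kernels on $\supp\eta$. If
{\rm GG}$(\psi)$ holds, then $\Delta(\phi)\le0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{rigid}]
By (\ref{main}), the conditions $\Gamma\to0$ and $\Delta\to0$ are
equivalent. The Mean Field law gives $\Delta(\psi)=0$, by (\ref{gg}) with
$n=2$ and $f=\psi(R_{12})$. It remains to prove the converse.

By Theorem \ref{ineq}, the limiting $\Delta$ is a nonnegative quadratic
form on $C[0,1]$, and $\Delta(\phi)\le\|\phi\|_\infty^2$. Its zero set
${\cal N}$ is therefore a closed linear subspace. It contains the
constants, and by hypothesis it contains $\psi$. Passing to the limit in
(\ref{allgg}) shows that GG$(\phi)$ holds for every $\phi\in{\cal N}$,
first for continuous $f$ and then for bounded measurable $f$. We show that
${\cal N}=C[0,1]$. We may assume $\psi(0)=0$.

In case (a), take $\phi(r)=a_kr^k$ and $\phi'=\psi-\phi$. Both define
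positive semidefinite kernels, by the Schur product theorem. Lemma
\ref{face} gives $\Delta(\phi)\le0$, hence $\Delta(\phi)=0$. So ${\cal N}$
contains all polynomials.

In case (b), the ultrametric inequality and the bound $x\cdot x'\ge0$ are
closed conditions, so they hold at all points of $\supp\eta$. For each $r$,
the relation $x\cdot x'>r$ is then symmetric and transitive there, and its
indicator is a positive semidefinite kernel. For $c\in[0,1]$ take
\[
\phi(y)=\psi(\min(y,c))=\int_0^c{\bf 1}\{y>r\}\,d\psi(r),\qquad
\phi'(y)=\int_c^1{\bf 1}\{y>r\}\,d\psi(r).
\]
Lemma \ref{face} again gives $\phi\in{\cal N}$. Together with the
constants, these functions span the continuous piecewise linear functions
of $\psi$, which are dense in $C[0,1]$.

In both cases GG$(\phi)$ holds for every continuous $\phi$, and therefore
for every bounded measurable $\phi$. The theorem of Panchenko and
Baffioni--Rosati concludes the proof.
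\end{proof}

We now specialize to the overlap $q$. Let
$X_J(r)=\lan{\bf 1}\{|q_{12}|\le r\}\ran$ and $X(r)=\overline{X_J(r)}$.
Theorem \ref{ineq} says that
\begin{equation}
\gamma(r):=X(r)(1-X(r))-3\Var X_J(r)\ \ge\ 0
\end{equation}
in every finite system. The equality $\gamma(r)=0$ is the relation examined
in \cite{JANUS}.

\begin{corollary}\label{site}
For any sequence of models (\ref{model}), and in particular for the $3-d$
Gaussian model as $L\to\infty$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\Gamma(e^{q^2})\to0$.
\item[(ii)] $\int_0^1\gamma(r)\,dr\to0$.
\item[(iii)] $\Gamma(q^2)\to0$ and the numerator of $B_{q-q}$ tends to zero.
\item[(iv)] Every limit of $(q_{ab}^2)$ has the Mean Field law.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{rigid}, applied along convergent subsequences, shows that (i)
and (iii) are each equivalent to (iv).

Since $\Gamma$ is a nonnegative quadratic form, $\sqrt\Gamma$ is a
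seminorm. From
\[
e^{q^2}=e-\int_0^12re^{r^2}\,{\bf 1}\{|q|\le r\}\,dr
\]
we get $\sqrt{\Gamma(e^{q^2})}\le2e\int_0^1\sqrt{\gamma(r)}\,dr$. So (ii)
implies (i).

Finally, assume (iv). Along a convergent subsequence, (\ref{gg}) gives
$\Delta({\bf 1}\{|q|\le r\})\to0$ at every continuity point $r$ of the
limiting law of $|q_{12}|$. By (\ref{main}), $\gamma(r)\to0$ at these
points, and (ii) follows by dominated convergence.
\end{proof}

In particular, $G(e^{q^2})\to1/3$ implies ultrametricity. Because the
sequence of models is arbitrary, the implication is uniform. For every
$\epsilon>0$ there is a $\delta>0$, independent of the lattice, the size
and the temperature, such that $\Gamma(e^{q^2})<\delta$ makes the numerator
of $B_{q-q}$ smaller than $\epsilon$. Otherwise a sequence of
counterexamples would contradict the corollary.

For the link overlap the linear relation is automatic, as in \cite{CG}. At
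the end of the appendix we check that
\begin{equation}
\Delta(\ell)\le\frac1{\beta^2|B|}
\label{link}
\end{equation}
for standard Gaussian couplings. Theorem \ref{rigid} with $R=(1+\ell)/2$
then gives the following.

\begin{corollary}
In the Gaussian model, in any dimension and at any fixed temperature, every
ultrametric infinite volume limit of the link overlap has the Mean Field
law. All limits are ultrametric if and only if $\Gamma(e^\ell)\to0$.
\end{corollary}

Two examples show what the hypotheses do. First, mix two Ruelle cascades
with different $\zeta$ but the same mean of $R_{12}$. The resulting array
is ultrametric and satisfies (\ref{gg}) for $\phi(r)=r$ and all $n$, yet it
does not have the Mean Field law. So the argument in the appendix of
\cite{IPR} cannot be completed from its stated hypotheses alone. This array
has $\Delta(\phi)<0$ for some $\phi$, and Theorem \ref{ineq} excludes it
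from our models.

Second, take two independent Sherrington--Kirkpatrick models at low
temperature, and let $R$ be the mean of their squared overlaps. Each
factor obeys (\ref{gg}) by \cite{AL}, so $\Delta(R)\to0$. But the mean of
two independent nontrivial cascades is not ultrametric. Thus a linear
$\psi$ cannot be allowed in (a) for a general positive overlap.

\section{$B_{qqq}$ and $B'_{qqq}$}

The cumulants $B_{qqq}$ and $B'_{qqq}$ of \cite{IPR} are the averages of
$|q_{12}q_{13}q_{23}|$ and $q_{12}q_{13}q_{23}$, divided by
$(\E q_{12}^2)^{3/2}$. The data there did not show whether the negative
part of this product disappears at large $L$. For Mean Field models it does
\cite{AL}. The same scalar relation settles the question here.

\begin{theorem}
Under the conditions of Corollary \ref{site}, every limit of the signed
array $(q_{ab})$ satisfies $q_{12}q_{13}q_{23}\ge0$ almost surely. Hence
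$B_{qqq}-B'_{qqq}\to0$ whenever $\E q_{12}^2$ stays away from zero.
\end{theorem}

\begin{proof}
Let $R=q^2$. In (\ref{allgg}) the function $f$ may depend on the signed
overlaps. Hence, given the signed overlaps of $n$ replicas, $R_{i,n+1}$ has
law $(\zeta+\sum_{j\le n,\,j\ne i}\delta_{R_{ij}})/n$ for each $i\le n$.

Put $a=R_{12}$ and $c=R_{23}$. For $n\ge3$ let $A_n$ be the event that
$0<a\le c$, that $R_{1i}=a$ for $2\le i\le n$, and that $R_{ij}=c$ for
$2\le i<j\le n$. By ultrametricity, every triple with nonzero product lies
in $A_3$ after a relabelling.

On $A_n$, ultrametricity shows that $A_{n+1}$ occurs exactly when
$R_{2,n+1}\ge c$ and $R_{i,n+1}\le c$ for all $i\le n$. Let $\kappa=n-1$ if
$a<c$, and $\kappa=n$ if $a=c$. Among the events $\{R_{i,n+1}>c\}$, those
with $i\ge2$, and also $i=1$ when $a=c$, are disjoint and contained in
$\{R_{2,n+1}\ge c\}$. There are $\kappa$ of them. When $a<c$, the event
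with $i=1$ does not meet $\{R_{2,n+1}\ge c\}$. So the conditional
probability of $A_{n+1}$ is
\[
\frac{\zeta[c,1]+\kappa-1-\kappa\,\zeta(c,1]}{n}
=\frac{\zeta\{c\}+(\kappa-1)\,\zeta[0,c]}{n}.
\]
This is almost surely positive, since $c$ has law $\zeta$, and it depends
only on $(a,c)$. Therefore
\[
p(a,c)={\mathbb P}(q_{12}q_{13}q_{23}<0\mid a,c,A_n)
\]
does not depend on $n$. By symmetry it is the conditional mean of $\theta$,
the fraction of pairs $2\le i<j\le n$ with $q_{1i}q_{1j}q_{ij}<0$.

On $A_n$, change the signs of the replicas so that $q_{1i}=\sqrt a$. The
matrix $(q_{ij}-a)_{2\le i,j\le n}$ is a Schur complement, so it is
positive semidefinite. Its diagonal entries are at most 1. Off the
diagonal, a fraction $\theta$ of its entries equal $-(\sqrt c+a)$, and the
rest equal $\sqrt c-a\ge0$. For odd $k$, the sum of the $k$th powers of all
entries is nonnegative, by the Schur product theorem. This gives
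\[
\theta\le\Big(\frac{\sqrt c-a}{\sqrt c+a}\Big)^k
+\frac1{(n-2)(\sqrt c+a)^k}.
\]
Letting $n\to\infty$ and then $k\to\infty$, we find $p(a,c)=0$.
\end{proof}

\section{Conclusions}

In the unperturbed Gaussian spin glass, the Mean Field values are upper
bounds for the sample to sample fluctuations, at every size and
temperature. Reaching the bound for the one function $e^{q^2}$ is
equivalent to the Mean Field law for all the overlaps. It implies
ultrametricity and the positivity of $q_{12}q_{13}q_{23}$. A quantity that
can be computed from two replica histograms therefore tests the whole
structure.

We have not shown that the bound is reached in three dimensions. The
criterion also does not say whether $\zeta$ is nontrivial, which has to be
read from $v$. Finally, we do not know whether $\Gamma(q^2)\to0$ alone, the
relation measured in \cite{IPR}, already implies ultrametricity.

\section{Appendix}

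Here we prove Lemma \ref{face}. The first step turns GG$(\psi)$ into
invariance under a Gaussian reweighting of any strength, that is, into
stochastic stability in the sense of \cite{AC,ARGUIN}. The second step is a
Cram\'er--Rao bound.

Given $\eta$, let $h$ and $h'$ be independent centred Gaussian fields on
$\supp\eta$, with covariances $\phi(x\cdot x')$ and $\phi'(x\cdot x')$.
These covariances are continuous, so the fields have measurable versions.
For $\lambda\ge0$ define the probability measure
\[
\eta_\lambda(dx)\propto
\exp\Big(\sqrt\lambda\,(h+h')(x)-\frac\lambda2\psi(|x|^2)\Big)\eta(dx),
\]
and let $\E_\lambda$ be the total average with replicas drawn from
$\eta_\lambda$.

\medskip\noindent
\emph{Step 1: the law of the overlaps does not depend on $\lambda$.}
Let $f$ be a bounded function of the off-diagonal overlaps of $n$ replicas,
and write $\psi_{ab}=\psi(R_{ab})$. Gaussian integration by parts gives,
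for any initial measure,
\begin{equation}
\frac d{d\lambda}\E_\lambda f=\E_\lambda{\cal L}f,
\label{derivative}
\end{equation}
where
\[
{\cal L}f=f\Big(\sum_{a<b\le n}\psi_{ab}-n\sum_{a\le n}\psi_{a,n+1}
+\frac{n(n+1)}2\psi_{n+1,n+2}\Big).
\]
Put
\[
P=\E_0f\sum_{a<b\le n}\psi_{ab},\qquad
Y=\E_0f\sum_{a\le n}\psi_{a,n+1},\qquad m=\E_0f\,\E_0\psi_{12}.
\]
Applying GG$(\psi)$ at each of the first $n$ replicas gives $nY=nm+2P$.
Applying it at replica $n+1$ gives $(n+1)\E_0f\psi_{n+1,n+2}=m+Y$. Hence
\begin{equation}
\E_0{\cal L}f=P-nY+\frac n2(m+Y)=0
\label{zero}
\end{equation}
for all $n$ and $f$.

We must extend (\ref{zero}) to $\lambda>0$. Attach to each replica its own
standard Gaussian variable $\xi$, and set
\[
H(x,\xi)=(h+h')(x)+\sqrt{\psi(1)-\psi(|x|^2)}\;\xi .
\]
Reweighting the pairs $(x,\xi)$ by $e^{\sqrt\lambda H}$ gives $x$ the law
$\eta_\lambda$. Before reweighting, and given the points $x^a$, the
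variables $H(x^a,\xi^a)$ are jointly Gaussian with covariances $\psi_{ab}$
and variance $\psi(1)$. So their law depends only on the off-diagonal
overlaps.

Let $u$ be a function of $H$ with values in $[\epsilon,1]$, where
$\epsilon>0$. Let $\Psi(\delta)$ be the average of $f$ after two
reweightings: one by $u$, and one of strength $\delta$ by an independent
copy of $(h,h')$. Expanding
$\lan u\ran^{-n}=\sum_k\binom{n+k-1}{k}\lan1-u\ran^k$, we obtain
\[
\Psi(\delta)=\sum_{k\ge0}\binom{n+k-1}{k}\E_\delta f_k,\qquad
f_k=f\;\E_H\prod_{a\le n}u^a\prod_{j\le k}(1-u^{n+j}).
\]
Here $u^a$ is the weight of replica $a$, and $\E_H$ averages over $h$, $h'$
and the $\xi^a$ at fixed points. Each $f_k$ is a function of the
off-diagonal overlaps of $n+k$ replicas, and
$|f_k|\le\|f\|_\infty(1-\epsilon)^k$. Since
$|{\cal L}f_k|\le C(n+k)^2(1-\epsilon)^k$, the series can be differentiated
term by term. By (\ref{zero}), $\Psi'(0)=0$.

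The two reweightings commute. By (\ref{derivative}), $\Psi'(0)$ is
therefore also the average of ${\cal L}f$ after reweighting by $u$ alone.
Now take $u$ to be $e^{\sqrt\lambda H}$ truncated to $[1/M,M]$ and divided
by $M$. As $M\to\infty$, the reweighted measures converge to $\eta_\lambda$
in total variation, almost surely. Bounded convergence gives
$\E_\lambda{\cal L}f=0$. By (\ref{derivative}), $\E_\lambda f$ is constant.

\medskip\noindent
\emph{Step 2: the upper bound on $\Delta(\phi)$.}
Fix $\lambda>0$ and draw $x^1$ from $\eta_\lambda$. Let $g$ and $V$ be the
mean and the variance of $\phi(x^1\cdot x)$ when $x$ has law
$\eta_\lambda$. Put $\alpha=\phi(|x^1|^2)$ and
\[
\Theta=\frac{h(x^1)}{\sqrt\lambda}-\alpha+g .
\]
Let $\partial$ be the derivative with respect to $h$ in the direction
$x\mapsto\phi(x^1\cdot x)/\sqrt\lambda$. Then
\[
\partial\log\frac{d\eta_\lambda}{d\eta}(x^1)=\alpha-g,\qquad
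\partial g=V,\qquad \partial\Theta=\frac\alpha\lambda+V .
\]
Gaussian integration by parts in $h$, at fixed $\eta$, $h'$ and $x^1$,
gives $\E_\lambda\Theta F=\E_\lambda\partial F$ for $F=1$, $g$ and
$\Theta$. That is,
\[
\E_\lambda\Theta=0,\qquad \E_\lambda\Theta g=\E_\lambda V,\qquad
\E_\lambda\Theta^2=\E_\lambda V+\frac{\E_\lambda\alpha}\lambda .
\]
Let $v$ and $t$ be computed from the variables $\phi(R_{ab})$. Then the
variance of $g$ is $t$, and $\E_\lambda V=v-t$. By Step 1, neither depends
on $\lambda$. The Cauchy--Schwarz inequality gives
\[
(v-t)^2\le t\,\Big(v-t+\frac{\|\phi\|_\infty}\lambda\Big).
\]
Using $y^2\ge(y-b)(y+b)$ with $y=v-t$ and $b=\|\phi\|_\infty/\lambda$, we
conclude that
\begin{equation}
\Delta(\phi)=v-2t\le\frac{\|\phi\|_\infty}\lambda .
\label{cr}
\end{equation}
Letting $\lambda\to\infty$ proves Lemma \ref{face}.

\medskip
The same integration by parts applies directly to the finite Gaussian
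model. Take $\eta$ uniform on the spin configurations, $h'=0$,
$h=|B|^{-1/2}\sum_eJ_e\sigma_e$ and $\lambda=\beta^2|B|$. Then
$\eta_\lambda$ is the Gibbs measure, the covariance of $h$ is $\ell$, and
$\alpha=1$. At this value of $\lambda$, inequality (\ref{cr}) is
(\ref{link}).

\begin{thebibliography}{99}

\bibitem{IPR} D. I\~niguez, G. Parisi and J. J. Ruiz-Lorenzo,
J. Phys. A {\bf 29} (1996) 4337.

\bibitem{GUERRA} F. Guerra, Int. J. Mod. Phys. B {\bf 10} (1996) 1675.

\bibitem{GG} S. Ghirlanda and F. Guerra, J. Phys. A {\bf 31} (1998) 9149.

\bibitem{BR} F. Baffioni and F. Rosati, Eur. Phys. J. B {\bf 17} (2000) 439.

\bibitem{PAN} D. Panchenko, Ann. of Math. {\bf 177} (2013) 383.

\bibitem{AL} P. M. Aronow and P. Lopatto, \emph{Overlap structure of mixed
even $p$-spin models}, arXiv:2609.17442.

\bibitem{ALMP} P. M. Aronow, P. Lopatto, E. Marinari and G. Parisi,
\emph{The local overlap law for the Edwards--Anderson model in high
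dimension}, arXiv:2612.47098.

\bibitem{CMS} P. Contucci, E. Mingione and S. Starr, J. Stat. Phys.
{\bf 151} (2013) 809.

\bibitem{CG} P. Contucci and C. Giardin\`a, J. Stat. Phys. {\bf 126} (2007)
917.

\bibitem{MNZ} E. Marinari, C. Naitza, F. Zuliani, G. Parisi, M. Picco and
F. Ritort, Phys. Rev. Lett. {\bf 81} (1998) 1698.

\bibitem{RS} F. Ritort and M. Sales, \emph{A conjectured scenario for
order-parameter fluctuations in spin glasses}, cond-mat/0003336.

\bibitem{JANUS} R. A. Ba\~nos et al., \emph{Sample-to-sample fluctuations
of the overlap distributions in the three-dimensional Edwards--Anderson
spin glass}, arXiv:1107.5772.

\bibitem{MMP} E. Marinari, J.-C. Mourrat and G. Parisi, \emph{The
Edwards--Anderson model in large dimension}, arXiv:2612.39737.

\bibitem{BM} J. Boursier and J.-C. Mourrat, \emph{Free energy of non-convex
multi-species Ising spin glasses with external fields}, arXiv:2610.18350.

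\bibitem{CHI} H.-B. Chen, F.-H. Ho and V. Issa, \emph{Free energy of
non-convex vector spin glasses}, arXiv:2610.18744.

\bibitem{BL} H. J. Brascamp and E. H. Lieb, J. Funct. Anal. {\bf 22} (1976)
366, Theorem 4.1.

\bibitem{DS} L. N. Dovbysh and V. N. Sudakov, J. Soviet Math. {\bf 27}
(1984) 3047.

\bibitem{BOOK} D. Panchenko, \emph{The Sherrington--Kirkpatrick Model}
(Springer, 2013), Chapters 1 and 2.

\bibitem{AC} M. Aizenman and P. Contucci, J. Stat. Phys. {\bf 92} (1998)
765.

\bibitem{ARGUIN} L.-P. Arguin and S. Chatterjee, \emph{Random overlap
structures: properties and applications to spin glasses}, arXiv:1011.1823.

\end{thebibliography}

\end{document}
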